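\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Ricci flows with small Ricci curvature]{Sharp Existence and Lifespan Theorems for Ricci Flows on Manifolds with Small Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how small the Ricci curvature must be to compensate for a large Riemann curvature in the existence theory of the Ricci flow. A complete manifold with $|Ric|\le 1$ admits a complete solution if $|Rm|(x)\le C(1+d(x,y)^2-\log|Ric|(y))$ for all $x,y$. In dimension 4 and above, every weaker condition of this form is satisfied by a manifold with no complete solution at all. In particular, bounded Ricci curvature does not imply short-time existence. We also show that the shortest lifespan among closed manifolds with $|Rm|\le1$ and $|Ric|\le\eps$ is comparable to $\log(1/\eps)$. These results remove the derivative assumptions from theorems of F.~He, and show that the resulting statements are optimal.
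\end{abstract}

\maketitle

\section*{Introduction}

By the work of Hamilton \cite{Ham82} and Shi \cite{Shi}, the Ricci flow $\partial_tg=-2Ric$ can be run from a complete metric with $|Rm|\le K$ for a time $c(n)/K$. A Ricci-flat metric does not move at all, so a small Ricci tensor should make up for a large curvature tensor. He \cite{He} proved two theorems to this effect, one on the lifespan and one on existence. In this paper we find the sharp form of both. Manifolds are connected, and a \emph{complete solution} is smooth on $M\times[0,T]$ with complete time slices; no curvature bound is implied. Unless stated otherwise, $c$ and $C$ are positive constants depending only on the dimension $n$.

The first theorem \cite[Theorem 0.1]{He} says that on a closed manifold with $|Rm|\le1$ and $|\nabla^mRic|\le\eps$ for $m=0,1,2$, the curvature does not double before the time $c\log(1/\eps)$. We show that the derivative bounds are unnecessary, and that by a comparable time the flow may already be singular.

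\begin{thm}\label{thm:life}
Let $n\ge4$ and $0<\eps\le\frac12$. Let $T_n(\eps)$ be the infimum of the maximal existence times of Ricci flows starting from closed $n$-manifolds with $|Rm|\le1$ and $|Ric|\le\eps$. Then
\[c\log(1/\eps)\le T_n(\eps)\le C\log(1/\eps).\]
Moreover, all these flows satisfy $|Rm|\le2$ up to the time $c\log(1/\eps)$.
\end{thm}

The second theorem \cite[Theorem 0.4]{He} allows unbounded curvature. Let $\rho_x$ be the largest $\rho$ such that $|Rm|\le\rho^{-2}$ and $|\nabla^mRic|\le(n-1)\rho^{-2-m}$, $m=1,2$, on $B(x,\rho)$. It produces a complete solution when there are $\alpha,\beta,\gamma>0$ with

(i) $|\nabla^mRic|(x)\le(n-1)\rho_x^{-2-m}e^{\beta-\alpha\rho_x^{-2}}$ for $m=0,1,2$,

(ii) $|\rho_x^{-2}-\rho_y^{-2}|\le\gamma$ whenever $d(x,y)<\rho_x+\rho_y$.

\noindent We replace these by one scale-invariant inequality without derivatives.

\begin{thm}\label{thm:exist}
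Let $(M,g)$ be a complete $n$-manifold. Suppose that for some $\tau>0$,
\begin{equation}\label{eq:H}
\tau|Ric|(y)\le\exp\Big(\frac{d(x,y)^2}{\tau}-\tau|Rm|(x)\Big)\quad\text{for all }x,y\in M.
\end{equation}
Then there is a complete solution $g(t)$, $t\in[0,c\tau]$, with $g(0)=g$, $|Ric|\le C/\tau$ and $\frac12g\le g(t)\le2g$. Unless $g$ is Ricci-flat, the solution has at most quadratic curvature growth.
\end{thm}

\begin{rem}\label{rem:He}
Conditions (i) and (ii) imply \eqref{eq:H} with $\tau=\tau(n,\alpha,\beta,\gamma)$; see section \ref{sec:exist}. The converse fails, since (i) bounds $\nabla Ric$, while every metric with $|Rm|\le K$ satisfies \eqref{eq:H} with $\tau=c/K$.
\end{rem}

Our main result is that neither the dependence on the distance nor the dependence on the curvature in \eqref{eq:H} can be weakened. Let $F:[0,\infty)^2\to(0,\infty)$ be nondecreasing in each variable, with $F(d,0)\to\infty$ as $d\to\infty$. Let $\mathcal M_F$ be the class of complete $n$-manifolds with $|Ric|\le1$ and
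\[|Rm|(x)\le F\big(d(x,y),\,-\log|Ric|(y)\big)\quad\text{whenever }Ric(y)\ne0.\]

\begin{thm}\label{thm:main}
For $n\ge4$ the following are equivalent.

(a) $F(d,\ell)/(1+d^2+\ell)$ is bounded.

(b) There is $T>0$ such that every member of $\mathcal M_F$ is the initial value of a complete solution on $[0,T]$.

(c) Every member of $\mathcal M_F$ is the initial value of a complete solution on some time interval of positive length.
\end{thm}

The construction also shows that (ii) cannot be dropped from He's theorem, or replaced by any growth condition that permits unbounded curvature.

\begin{thm}\label{thm:non}
Let $n\ge4$ and let $\omega:[0,\infty)\to(0,\infty)$ be nondecreasing and unbounded. There is a complete pointed $n$-manifold $(M,g,p)$ which is not the initial value of any complete solution, although it satisfies (i), $|Rm|\le\omega(d(p,\cdot))$, and $|\nabla^mRic|\to0$ at infinity for $m=0,1,2$.
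\end{thm}

\begin{rem}
Our examples are collapsed, so they say nothing about manifolds whose unit balls have a uniform lower volume bound. We do not determine the best constants in Theorem \ref{thm:life}.
\end{rem}

Solutions from metrics of unbounded curvature are known to exist on surfaces \cite{GT}, under nonnegative complex sectional curvature \cite{CRW}, and on noncollapsed 3-manifolds with a lower Ricci bound \cite{Hoc}. Complete manifolds with no complete solution were recently found by Peachey \cite{Pea}, following a proposal of Topping. They contain thinner and thinner necks, and their scalar curvature is unbounded. As in \cite{Pea}, we control arbitrary complete solutions by the pseudolocality theorem in the preprint of Huang and Peng \cite{HP}. It is needed only for Theorem \ref{thm:non} and for (c)$\Rightarrow$(a).

When the Ricci curvature is small, the necks have to be created by the flow. For this we use the instability of the Riemannian Schwarzschild metric, discovered by Gross, Perry and Yaffe \cite{GPY}. Headrick and Wiseman \cite{HW} observed numerically that it can collapse the central sphere, and Takahashi \cite{Tak} constructed an ancient solution leaving this metric. Hughes \cite{Hug} obtained singularities from $L^2$-small perturbations of the Taub-Bolt metric. Gluing Schwarzschild metrics into manifolds with small Ricci curvature goes back to Anderson \cite{And92}.

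In section \ref{sec:schw} we find inequalities among the Ricci eigenvalues which are preserved by the flow, in the spirit of \cite{AK,App}. They make the area of the central sphere a concave function of time, and this leads to a singularity. In section \ref{sec:non} we show that no distant perturbation can remove it, using a codimension two version of the neck estimate in \cite{Pea}.

The positive results are proved in sections \ref{sec:local} and \ref{sec:exist} by a $C^0$ estimate for the Ricci-DeTurck flow, an approach due to Shi \cite{Shi} and Simon \cite{Sim}. They all follow from the next statement. After rescaling, with $f$ an affine function of $d(p,\cdot)$, it also gives the Gaussian transfer rate for $|Ric|$ in \cite[Theorem 0.7]{He} without derivative assumptions.

\begin{thm}\label{thm:transfer}
Let $(M,g)$ be complete, and let $f\ge0$ be a $1$-Lipschitz function with $|Rm|\le f^2$ and $|Ric|\le e^{-f^2}$. Then there is a complete solution $g(t)$, $t\in[0,c]$, with $g(0)=g$ and
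\[|Rm|_{g(t)}\le C(1+f)^2,\qquad|Ric|_{g(t)}\le Ce^{-f^2/8}.\]
\end{thm}

\section{Local estimates for the Ricci-DeTurck flow}\label{sec:local}

The Ricci-DeTurck flow with background and initial metric $g$ is
\[\partial_t\hat g=-2Ric(\hat g)+\mathcal L_W\hat g,\qquad W^k=\hat g^{ij}(\hat\Gamma^k_{ij}-\Gamma^k_{ij}).\]
Write $\hat g=g+h$ and $P=\partial_t-\hat g^{ij}\nabla_i\nabla_j$, where unmarked quantities refer to $g$. By \cite[Lemma 2.1]{Shi}, for $|h|\le\frac12$ the equation has the form
\begin{equation}\label{eq:DT}
Ph=-2Ric+E(h,\nabla h),\qquad|E|\le C(|Rm||h|+|\nabla h|^2).
\end{equation}
No derivative of the curvature appears here, so $L^p$ estimates apply.

Fix $p=2n+4$. Let $B_r$ denote concentric balls, or half-balls, in $\R^n$. For $t_0>0$ let $Q_r=B_r\times(\max\{0,t_0-r^2\},t_0)$.

\begin{lem}\label{lem:Lp}
Given $C_0$, there is $\delta=\delta(n,C_0)>0$ with the following property. Let $h$ be a smooth $n\times n$ matrix-valued function on $\overline{Q}_1$, vanishing at $t=0$ and on the flat boundary, where these are present. Suppose $|h|\le\eta\le\delta$, $|a^{ij}-\delta^{ij}|\le\delta$ and
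\[|\partial_th-a^{ij}\partial_i\partial_jh|\le C_0|\partial h|^2+C_1|\partial h|+\varphi.\]
Then $\|h\|_{W^{2,1}_p(Q_{1/2})}\le C'(\eta+\|\varphi\|_{L^p(Q_1)})$, where $C'=C'(n,C_0,C_1)$.
\end{lem}

\begin{proof}
Let $\zeta$ be a cut-off function equal to $1$ on $Q_{1/2}$, vanishing near the spherical boundary and near $t=t_0-1$. Put $I=\|\zeta^2\partial^2h\|_p+\|\zeta^2\partial_th\|_p$ and $J=\|\zeta\partial h\|_{2p}$. Integration by parts in $\int\zeta^{2p}|\partial h|^{2p}$ and H\"older's inequality give $J^2\le C\eta(I+J)$. Hence $J^2\le C(\eta I+\eta^2)$. The $L^p$ estimate for the heat operator \cite[Chapter IV]{LSU}, applied to $\zeta^2h$, gives
\[I\le C(\delta I+C_0J^2)+C'(J+\eta+\|\varphi\|_p).\]
Insert the bound for $J$, use $C'\sqrt{\eta I}\le I/4+C'^2\eta$, and absorb the multiples of $I$ by taking $\delta$ small.
\end{proof}

\begin{lem}\label{lem:local}
There is $\delta_1(n)>0$ with the following property. Let $(M,g)$ be complete, with $|Rm|\le K$ and $|Ric|\le\eta K$ on $B=B(x,K^{-1/2})$. Let $h$ be a smooth solution of \eqref{eq:DT} on $B\times[0,t_0]$ with $h(0)=0$ and $|h|\le\min\{\eta,\delta_1\}$. Then at $(x,t_0)$,
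\[|\nabla h|\le C\eta\sqrt K,\qquad|Rm(\hat g)|\le CK,\qquad|Ric(\hat g)|\le C\eta K.\]
\end{lem}

\begin{proof}
We may assume $\eta\le C$. Pull back by $\exp_x$, and rescale so that $K$ is a small dimensional constant. There are harmonic coordinates on $B_1$, centered at $x$, in which $g_{ij}$ is as close to $\delta_{ij}$ as we wish and is bounded in $C^1\cap W^{2,p}$ \cite{And90}. Lemma \ref{lem:Lp} applies with $\varphi=C\eta(1+|\partial^2g|)$, so $\|h\|_{W^{2,1}_p(Q_{1/2})}\le C\eta$. As $p>n+2$, we get $|\partial h|\le C\eta$ on $Q_{1/2}$.

By the coordinate formula for the curvature, the functions
\[u=(1+|Rm(\hat g)|_{\hat g}^2)^{1/2},\qquad v=(\eta^2+|Ric(\hat g)|_{\hat g}^2)^{1/2}\]
satisfy $\|u\|_p\le C$ and $\|v\|_p\le C\eta$ on $Q_{1/2}$. At $t=0$ we have $u\le C$ and $v\le C\eta$. On functions $P=\partial_t-\Delta_{\hat g}-W$, so the evolution equations of the curvature give $Pu\le Cu\cdot u$ and $Pv\le Cu\cdot v$. The leading coefficients of $P$ are Lipschitz in space, its drift is bounded, and the potential $Cu$ is bounded in $L^p$. The local boundedness of subsolutions \cite[Chapter III, \S8]{LSU} gives $u\le C$ and $v\le C\eta$ on $Q_{1/4}$.
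\end{proof}

\section{Existence and transfer rate of Ricci flows}\label{sec:exist}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
Step 1: Regularize $f$.

Define the continuous function $w(y)=\sup_z\{1+f(z)-d(y,z)^2\}$. Then $1+f\le w\le\frac54+f$, and the supremum is attained at some $z$ with $d(y,z)\le1$. On $B(y,1)$ we have $|Rm|\le w(y)^2$. By Hessian comparison for $d(\cdot,z)^2$, there is a smooth function $\tilde w\le w$ near $y$ such that
\begin{equation}\label{eq:support}
\tilde w=w,\qquad|\nabla\tilde w|\le2,\qquad\nabla^2\tilde w\ge-Cw\,g\qquad\text{at }y.
\end{equation}

\noindent Step 2: Solve a Dirichlet problem.

Let $D$ be a smooth compact domain, and let $0\le\chi\le1$ be smooth and supported in its interior. If $M$ is closed, take $D=M$ and $\chi=1$. Consider the strictly parabolic system $Ph=-2\chi Ric+E(h,\nabla h)$, with $h=0$ on the parabolic boundary. All compatibility conditions hold, so it has a smooth solution for a short time. Choose $\delta_2(n)\le\delta_1$ so small that, while $|h|\le\delta_2$, the term $C|h||\nabla h|^2$ in $P|h|^2$ is absorbed by $-2\hat g^{ij}\langle\nabla_ih,\nabla_jh\rangle$. Then
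\begin{equation}\label{eq:h2}
P|h|^2\le C_1w^2|h|^2+e^{-2f^2},\qquad C_1=C_1(n).
\end{equation}
For $\sigma>0$ and $t\le1/(2N)$ let $H=(t+\sigma)\exp(4+(Nt-1)w^2)$. Suppose $|h|^2$ first reaches $H$ at $(y,t)$. This is not on the parabolic boundary. Replacing $w$ by $\tilde w$ increases $H$ near $y$, so \eqref{eq:support} gives
\[P|h|^2\ge e^{4-w^2}+(N-C)w^2|h|^2\quad\text{at }(y,t).\]
Since $w^2<2f^2+4$, this contradicts \eqref{eq:h2} if $N=C+C_1$. Letting $\sigma\to0$, we obtain
\begin{equation}\label{eq:C0}
|h|^2\le t\,e^{4-f^2/2}.
\end{equation}
In particular $|h|\le\delta_2/2$ as long as $t\le c$. Cover $D$ by finitely many small interior and boundary charts in which $g$ is almost Euclidean. Lemma \ref{lem:Lp} bounds $\partial h$ in a H\"older norm, and Schauder estimates bound all higher derivatives. Thus the solution extends to $[0,c]$.

\smallskip
\noindent Step 3: Pass to the limit and remove the gauge.

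Let the sets $\{\chi=1\}$ exhaust $M$. The interior estimates on a fixed compact set are eventually independent of $D$. So a subsequence converges to a smooth solution of \eqref{eq:DT} on $M\times[0,c]$ satisfying \eqref{eq:C0}. With $K=(1+f(x))^2$ we have $f(x)^2-2\le f^2\le K$ on $B(x,K^{-1/2})$. Lemma \ref{lem:local} with $\eta=Ce^{-f(x)^2/4}$ yields
\[|W|\le C,\qquad|Rm(\hat g)|\le C(1+f)^2,\qquad|Ric(\hat g)|\le C(1+f)^2e^{-f^2/4}.\]
Hence $-W$ generates diffeomorphisms $\Psi_t$, which move points by at most $1$ if $c$ is small. The Ricci flow $g(t)=\Psi_t^*\hat g(t)$ is complete and has the stated bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
We may assume that $\tau=1$ and that $g$ is not Ricci-flat. Let
\[f(y)=\sup_x\big\{|Rm|(x)^{1/2}-d(x,y)\big\}\ge|Rm|(y)^{1/2}.\]
When the expression in braces is nonnegative, its square is at most $|Rm|(x)-d(x,y)^2\le-\log|Ric|(y)$. Thus $f$ is finite somewhere, hence finite everywhere and $1$-Lipschitz, and $|Ric|\le e^{-f^2}$. Apply Theorem \ref{thm:transfer}, and decrease $c$ to get the equivalence of the metrics.
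\end{proof}

\begin{proof}[Proof of Remark \ref{rem:He}]
Let $u=1/\rho$. Move from $x_0=x$ towards $y$ along a minimizing geodesic in steps $d(x_k,x_{k+1})=\rho_{x_k}$, until $d(x_k,y)\le\rho_{x_k}$. By (ii), $u(x_k)-u(x_{k+1})\le\gamma\,d(x_k,x_{k+1})$, and $u\le u(y)+\sqrt\gamma$ at the last point. So
\[|Rm|(x)\le u(x)^2\le3\big(u(y)^2+\gamma^2d(x,y)^2+\gamma\big).\]
By (i), $|Ric|(y)\le2(n-1)\alpha^{-1}e^{\beta-\alpha u(y)^2/2}$. Together these give \eqref{eq:H} for small $\tau$.
\end{proof}

The lower bound in Theorem \ref{thm:life} is part of the following corollary. Recall that complete solutions with bounded curvature are unique \cite{CZ}.

\begin{cor}\label{cor:double}
Let $(M,g)$ be complete, with $|Rm|\le1$ and $|Ric|\le\eps\le\frac12$. Then the solution with bounded curvature exists on $[0,c\log(1/\eps)]$, and there $|Rm|\le2$ and $|Ric|\le C\eps^{1/16}$.
\end{cor}

\begin{proof}
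By the maximum principle, $|Rm|\le\frac32$ on some interval $[0,c_0(n)]$. So we may assume $\tau=\frac12\log(1/\eps)\ge1$. Theorem \ref{thm:transfer} applies to $\tau^{-1}g$ with $f=\sqrt\tau$, because $\tau\eps\le e^{-\tau}$. Scaling back, $|Rm|\le C$ and $|Ric|\le Ce^{-\tau/8}$ on $[0,c\tau]$. For $t\ge c_0$, Shi's estimates and interpolation give
\[\sup|\nabla^2Ric|\le C\big(\sup|Ric|\,\sup|\nabla^4Ric|\big)^{1/2}\le Ce^{-\tau/16}.\]
As in \cite{He}, we finish by integrating $\partial_t|Rm|\le C(|\nabla^2Ric|+|Rm||Ric|)$. The total increase after time $c_0$ is at most $Cc\,\tau e^{-\tau/16}$, which is less than $\frac12$ for small $c$.
\end{proof}

\section{Lifespan of Ricci flows near the Schwarzschild metric}\label{sec:schw}

\subsection{A preserved system of inequalities}
We consider complete metrics on $\R^2\times S^2$ of the form
\begin{equation}\label{eq:ansatz}
g=ds^2+a(s)^2d\theta^2+b(s)^2g_{S^2},\qquad s\ge0,\quad\theta\in\R/2\pi\mathbb Z.
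\end{equation}
A prime denotes $\partial_s$. Smoothness requires $a$ to be odd with $a'(0)=1$, and $b$ to be even. The sphere $\{s=0\}$ is called the \emph{bolt}, and $b_0$ is its radius. These are the $O(2)\times O(3)$-invariant metrics, so solutions with bounded curvature keep this form.

Let $A=a'/a$ and $B=b'/b$. Use the index $0$ for $\partial_s$, $1$ for the circle and $2,3$ for the sphere. The curvature operator is diagonal, with entries
\[K_{01}=-A'-A^2,\quad K_{02}=-B'-B^2,\quad K_{12}=-AB,\quad K_{23}=b^{-2}-B^2.\]
The Ricci eigenvalues are $\lambda_0=K_{01}+2K_{02}$, $\lambda_1=K_{01}+2K_{12}$ and $\lambda_2=\lambda_3=K_{02}+K_{12}+K_{23}$. Define
\[X=\lambda_0-\lambda_1,\qquad Y=\lambda_2-\lambda_0,\qquad Z=AB-A'=A^2+K_{01}-K_{12}.\]
The functions $X$ and $Y$ are smooth. At the bolt $X=B=0$, while $A$ and $Z$ tend to $+\infty$. With $R$ the scalar curvature, we have
\begin{gather}
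X=2(K_{02}-K_{12}),\qquad K_{01}=K_{23}-Y-\tfrac12X,\qquad R=4\lambda_2-X-2Y,\label{eq:alg}\\
(b^3K_{23})'=b^2b'(\lambda_2+\tfrac12X),\qquad(b'/a)'=-\frac{b}{2a}X,\label{eq:mass}\\
\lambda_2'=\tfrac12X'+AX-2BY.\label{eq:bianchi}
\end{gather}
The last equation is the contracted Bianchi identity.

Let $\Box=\partial_t-\Delta$. Under the Ricci flow $\partial_t\lambda_i=(\Delta Ric)_{ii}+2\sum_jK_{ij}\lambda_j$, that is,
\begin{align}
\Box\lambda_0&=-2A^2X+4B^2Y+2K_{01}\lambda_1+4K_{02}\lambda_2,\notag\\
\Box\lambda_1&=2A^2X+2K_{01}\lambda_0+4K_{12}\lambda_2,\notag\\
\Box\lambda_2&=-2B^2Y+2K_{02}\lambda_0+2K_{12}\lambda_1+2K_{23}\lambda_2.\label{eq:l2}
\end{align}
Subtracting, we obtain
\begin{align}
\Box X&=(-4A^2-2K_{01}+2\lambda_2)X+4B^2Y,\label{eq:X}\\
\Box Y&=2ZX+qY,\qquad q=2K_{01}+2K_{23}-6B^2.\label{eq:Y}
\end{align}
Put $S=A^2+2B^2$. Invariant functions satisfy $\Box(u')=(\Box u)'-Su'$. From $\Box\log a=0$ and $\Box\log b=-b^{-2}$ we get
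\begin{equation}\label{eq:AB}
\Box A=-SA,\qquad\Box B=(2b^{-2}-S)B.
\end{equation}
Hence $\Box A'=-2SA'-2A^2A'-4ABB'$ and $\Box(AB)=2(b^{-2}-S)AB-2A'B'$. Using $A'=AB-Z$ and $b^{-2}+B'+A^2=Y+Z$, we find
\begin{equation}\label{eq:Z}
\Box Z=(-4A^2-4B^2+2B'+2AB)Z+2ABY.
\end{equation}

\begin{defn}
A metric \eqref{eq:ansatz} is \emph{admissible} if $A,B,X,Y,Z\ge0$.
\end{defn}

\begin{prop}\label{prop:cone}
Admissibility is preserved by complete solutions with bounded curvature.
\end{prop}

\begin{proof}
On a compact time interval $b$ has a positive lower bound, so $B$, $B'$, $AB$, $X$, $Y$ and $Z-A^2$ are bounded. In this proof $C$ depends on these bounds. Also $A$ is bounded below, since otherwise $A'\le C-A^2$ would make it blow up at a finite $s$. We use the maximum principle for bounded continuous functions which satisfy $\Box u\le Cu$ in the barrier sense wherever they are positive. By \eqref{eq:AB} it applies to $\max\{0,-A\}$ and $\max\{0,-B\}$, which vanish at the bolt. Thus $A,B\ge0$.

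Now let $u=\max\{0,-X,-Y,-X-Y,-Z\}$. Consider a point off the bolt with $u>0$. If $u=-X$ or $u=-Z$, then $\Box u\le Cu$ by \eqref{eq:X} or \eqref{eq:Z}, because $-Y\le u$. If $u=-Y$, then $X\ge0$, and
\[\Box(-Y)\le-2ZX+Cu\le Cu.\]
If $u=-X-Y$, then $-u\le X,Y\le0$, and
\[\Box(-X-Y)\le2A^2X+Cu\le Cu.\]
At a point of the bolt with $u>0$ we have $u=-Y=-X-Y$, and $ZX$ and $A^2X$ have a common finite limit. Use the first inequality if this limit is nonnegative, and the second otherwise. We conclude that $u\equiv0$.
\end{proof}

The next lemma is the mechanism that produces a singularity.

\begin{lem}\label{lem:concave}
Along an admissible solution, let $\mu(t)=b_0^2$, and let $\xi,\kappa\ge0$ be the values of $X/a^2$ and $AB$ at the bolt. Then, with $\lambda_2$ evaluated at the bolt,
\[\dot\mu=-2\mu\lambda_2=-2+4\mu\kappa,\qquad\ddot\mu=-8\mu\xi\le0.\]
\end{lem}

\begin{proof}
At the bolt $K_{02}=K_{12}=-\kappa$, $K_{23}=1/\mu=\lambda_2+2\kappa$ and $\lambda_0=\lambda_1=\lambda_2-Y$. This gives the first formula, and \eqref{eq:l2} becomes $\Box\lambda_2=2\lambda_2^2+4\kappa Y$. By \eqref{eq:bianchi}, $\Delta\lambda_2=2\lambda_2''=4\xi-4\kappa Y$ there. Hence $\partial_t\lambda_2=2\lambda_2^2+4\xi$, which gives the second formula.
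\end{proof}

\begin{lem}\label{lem:point}
An admissible metric with $R\ge-\eta$, $\eta\ge0$, has the following properties.

(1) $|Ric|\le C(\lambda_2+\eta)$ and $|Rm|\le C(\lambda_2+b^{-2}+\eta)$.

(2) $\lambda_2\le b^{-2}+C\big((b^{-1}+\sqrt\eta)\sup|\nabla Rm|\big)^{1/2}$.

(3) Each of $K_{01},K_{23},-2K_{02},-2K_{12}$ is within $C\sup|Ric|$ of $b_0/b^3$.
\end{lem}

\begin{proof}
By \eqref{eq:alg}, $0\le X+2Y\le4\lambda_2+\eta$, which bounds $|Ric|$. Integrate the first equation in \eqref{eq:mass} from the bolt, where $b^3K_{23}=b_0$. Since $b'\ge0$, we get $K_{23}\ge-\eta$ and $|K_{23}-b_0/b^3|\le C\sup|Ric|$. Together with $K_{23}\le b^{-2}$, $K_{02}+K_{12}=\lambda_2-K_{23}$ and \eqref{eq:alg}, this proves (1) and (3). It also shows that $0\le B\le b^{-1}+\sqrt\eta$. Integrating $\lambda_2\le b^{-2}-B'$ over $[s,s+l]$ gives
\[\lambda_2(s)\le b(s)^{-2}+B(s)/l+Cl\sup|\nabla Rm|,\]
and (2) follows by optimizing in $l$.
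\end{proof}

We will use the following compactness property. Consider admissible solutions on a common time interval, with uniform bounds on the curvature and its derivatives, and with $b_0$ bounded above and away from zero. Then a subsequence converges locally smoothly, in Fermi coordinates about the bolt at a fixed time, to an admissible solution on $\R^2\times S^2$. No degeneration occurs, since $a$ and $b$ are nondecreasing and solve $a''=-K_{01}a$ and $b''=-K_{02}b$.

\subsection{Upper bound for the lifespan}
Fix a smooth function $\phi$ with $\phi=0$ on $(-\infty,1]$, $\phi'>0$ on $(1,2)$, and $\phi=1$ on $[2,\infty)$. For large $L$ let $\eps=e^{-L}$, and define for $r\ge1$
\[g_L=\frac{dr^2}{V}+4V\,d\theta^2+r^2g_{S^2},\qquad V=1-\frac1r+\frac\eps r\int_0^rx^2\phi(x/L)\,dx.\]
This is the Ricci-flat Schwarzschild metric on $\{r\le L\}$. As $r\to\infty$ we have $a,b\to\infty$ and $A,B\to\sqrt{\eps/3}$, and the derivatives of $A,B$ tend to zero. So $g_L$ is complete, and its pointed limit at infinity is the hyperbolic space of curvature $-\eps/3$. Direct calculation gives
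\[X=0,\qquad\lambda_2=-\eps\phi(r/L),\qquad Y=\frac{\eps r}{2L}\phi'(r/L),\qquad K_{23}=\frac{1-V}{r^2}\ge\frac1{r^3}+\frac{\lambda_2}3.\]
Hence $2AB=K_{23}-\lambda_2>0$. Also
\[Z=A^2+\tfrac32K_{23}-\tfrac12\lambda_2-Y\ge\tfrac32r^{-3}-Y>0,\]
because $Y\le Ce^{-L}$ and $Y=0$ for $r\ge2L$. Thus $g_L$ is admissible. Uniformly in $L$, its injectivity radius is bounded below and
\begin{equation}\label{eq:gL}
|\nabla^mRm|\le C_m(r^{-3}+e^{-L}),\qquad|\nabla^mRic|\le C_me^{-L}.
\end{equation}

Let $g_L(t)$, $0\le t<T_L\le\infty$, be the maximal solution with bounded curvature on compact time intervals. It is admissible and satisfies $R\ge-C\eps$. By Corollary \ref{cor:double} there is $c_1>0$ such that
\begin{equation}\label{eq:early}
|Rm|\le C,\qquad|Ric|\le Ce^{-L/16}\qquad\text{for }t\le c_1L.
\end{equation}

\begin{thm}\label{thm:sing}
For all sufficiently large $L$ we have $T_L\le CL$.
\end{thm}

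\begin{proof}
Otherwise $T_L/L\to\infty$ along a sequence $L\to\infty$. Fix $\Lambda>c_1$, and let $o(1)$ denote quantities which tend to zero uniformly for $t\in[0,\Lambda L]$. The function $\mu$ is positive and concave on $[0,T_L)$, with $\mu(0)=1$ and $\dot\mu(0)=0$. So $1-t/T_L\le\mu\le1$ and $0\le-\dot\mu/\mu\le1/(T_L-t)$. Therefore
\begin{equation}\label{eq:bolt}
b_0=1+o(1),\qquad\lambda_2=o(1)\ \text{ at the bolt}.
\end{equation}

\noindent Step 1: Show that $\sup|Ric|=o(1)$.

If not, there are $\delta\in(0,1)$ and, along a subsequence, first times $t_L\in[c_1L,\Lambda L]$ at which $\sup|Ric|=\delta$. Up to these times $|Rm|\le C$ by Lemma \ref{lem:point}(3), and Shi's estimates bound the derivatives. Choose $x_L$ with $|Ric|(x_L,t_L)\ge\delta/2$. By Lemma \ref{lem:point}(1) and (2), $b(x_L,t_L)\le C(\delta)$.

A subsequence of $g_L(t_L+t)$, $t\in[-1,0]$, converges to an admissible solution with $R\ge0$. By \eqref{eq:alg} and \eqref{eq:bolt}, $R=0$ at its bolt. The strong maximum principle for $\Box R=2|Ric|^2$ shows that the limit is Ricci-flat. By Lemma \ref{lem:point}(3) it has $b''=1/(2b^2)$, so $b\to\infty$ as $s\to\infty$. Since $b$ is nondecreasing for each $L$, the points $x_L$ stay within a bounded distance of the bolt. This contradicts $|Ric|(x_L,t_L)\ge\delta/2$.

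\smallskip
\noindent Step 2: Bound $Y$ from below near the bolt.

By \eqref{eq:early}, for $t\le c_1L$ the metrics $g_L(t)=(1+o(1))g_L$ have uniformly bounded geometry. By \eqref{eq:Y}, $Y\ge0$ satisfies $\Box Y\ge-CY$. The weak Harnack inequality gives $\vartheta>0$, independent of $L$, with the following property for $t+1\le c_1L$. If $Y\ge\eta$ on a unit $g_L$-ball at time $t$, then $Y\ge\vartheta\eta$ on the concentric ball of radius $1+4/c_1$ at time $t+1$.

Initially $Y\ge ce^{-L}$ on a unit ball centered at $r=3L/2$. After $t_1=\lfloor c_1L\rfloor$ steps, $Y\ge c\vartheta^{t_1}e^{-L}$ on the concentric ball of radius $3L$. Hence
\[Y(\cdot,t_1)\ge e^{-C_2L}\quad\text{on }\{b\le2\},\]
where $C_2$ is independent of $L$ and $\Lambda$.

\smallskip
\noindent Step 3: Show that $Y$ grows exponentially.

We work on the compact sets $\{b\le2\}$. Let $\psi=b^{-3}-\frac18$, so that $0\le\psi\le1$. (Compare the destabilizing tensor in \cite{BO}.) By Step 1, \eqref{eq:bolt} and Lemma \ref{lem:point}(3), we have $B^2=b^{-2}-b^{-3}+o(1)$ and
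\[q=\frac{10-6b}{b^3}+o(1),\qquad\Box\psi=\frac{3}{b^3}\Big(\frac1{b^2}-3B^2\Big)=\frac{9-6b}{b^6}+o(1).\]
The maximum of $b^3(10-6b)$ is $625/128<5$. So for large $L$,
\[q\psi-\Box\psi=\frac1{b^6}\Big(1-\frac{b^3(10-6b)}8\Big)+o(1)\ge\frac3{512}+o(1)\ge\frac\psi{200}.\]
Since $\Box Y\ge qY$, and $\psi=0\le Y$ where $b=2$, the maximum principle gives
\[Y\ge e^{-C_2L+(t-t_1)/200}\,\psi,\qquad t_1\le t\le\Lambda L.\]
If $\Lambda>c_1+200C_2$, then $Y$ at the bolt at time $\Lambda L$ tends to infinity. This contradicts Step 1.
\end{proof}

\subsection{The singularity is cylindrical}

\begin{prop}\label{prop:cyl}
Fix a large $L$ and write $T=T_L$. As $t\to T$, the metrics $(T-t)^{-1}g_L(t)$, based at the bolt, subconverge to the product of the flat plane and the round sphere of scalar curvature $1$.
\end{prop}

\begin{proof}
Let $Q=Q(t)$ be the supremum of $|Rm|$ up to time $t$; it tends to infinity as $t\to T$. Take a point, at a time $t'\le t$, where $|Rm|\ge Q/2$. For large $Q$, Shi's estimate gives $|\nabla Rm|\le CQ^{3/2}$ at time $t'$. Since $\mu\le1$ is nonincreasing, Lemma \ref{lem:point} gives $Q\le C\mu(t)^{-1}+CQ^{3/4}\mu(t)^{-1/4}$. Hence $Q\le C/\mu$ and $\mu\to0$. By Lemma \ref{lem:concave}, $-\dot\mu$ increases to some $\sigma\in(0,2]$.

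Therefore the parabolic rescalings about $T$ subconverge to an admissible solution on $(-\infty,0)$ with $\mu=\sigma|t|$ and $\sup|t||Rm|<\infty$. On this limit $\xi\equiv0$ by Lemma \ref{lem:concave}. By \eqref{eq:X} and $\Box a^2=-4A^2a^2$, the smooth function $\tilde X=X/a^2\ge0$ satisfies
\[\partial_t\tilde X=\Delta\tilde X+4A\tilde X'+2(\lambda_2-K_{01})\tilde X+4(B/a)^2Y.\]
It vanishes at the bolt for all $t$. So $0=6\tilde X''+4\kappa^2Y$ there, and thus $\kappa^2Y=0$.

Suppose $Y=0$ at the bolt at a time $t_0$. By \eqref{eq:Y} and the strong maximum principle, $Y\equiv0$ and $ZX\equiv0$ for $t\le t_0$. Since $Z>0$ near the bolt, \eqref{eq:Z} and the strong maximum principle give $Z>0$ everywhere. So $X\equiv0$, and the metric is Einstein with constant $1/(2|t|)>0$. This contradicts Myers' theorem.

Hence $\kappa=0$ for all $t$. By \eqref{eq:mass}, $b'/a\ge0$ is nonincreasing, and its value at the bolt is $b_0\kappa=0$. So $b$ is constant in space. The limit is then the product of a shrinking sphere, extinct at time $0$, and a complete ancient solution on $\R^2$ with $\sup|t||Rm|<\infty$. A complete ancient surface with this bound is flat or round \cite[Theorem 26.1]{Ham95}, so this one is flat.
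\end{proof}

\section{Nonexistence of Ricci flows}\label{sec:non}

\subsection{Persistence of the singularity}
We use pseudolocality in the following form.

\begin{lem}[Huang-Peng]\label{lem:pseudo}
Let $g(t)$, $t\in[0,T]$, be a complete solution. Suppose $g(0)$ has $|Rm|\le\varrho^{-2}$ and injectivity radius at least $\varrho$ on $B_{g(0)}(x,8\varrho)$. Then $|Rm|\le C\varrho^{-2}$ on $B_{g(0)}(x,\varrho)\times[0,\min\{T,c\varrho^2\}]$.
\end{lem}

This is \cite[Corollary 5.4]{HP} combined with the local maximum principle of \cite{LT}; the deduction is written out in the proof of \cite[Lemma 2.1]{Pea}. Theorem \ref{thm:life} needs it only for solutions with bounded curvature, where \cite{Per,CTY} can replace \cite{HP}.

The next lemma is a variant of \cite[Lemma 3.1]{Pea}. There a real-valued solution of the heat equation must vanish by connectedness. Our neck does not separate, so we use a map to $\R^2$ and its degree.

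\begin{lem}\label{lem:neck}
Let $g(t)$, $0\le t\le\varrho^2/100$, be a smooth Ricci flow on a compact manifold $U$ with boundary, of dimension $n\ge4$. Let $\Phi$ be a continuous $\R^2$-valued solution of $\Box\Phi=0$, with $|\nabla\Phi|^2\le3$, and with $|\Phi|=\varrho$ on $\partial U$. Suppose $R\ge-\varrho^{-2}$ on the parabolic boundary, and $R\ge700n\varrho^{-2}$ on $\{|\Phi|<\varrho\}$ at $t=0$. Then $\Phi(\cdot,t)$ has no zero for some $t$.
\end{lem}

\begin{proof}
Scale so that $\varrho=1$. For $t<1/100$ let
\[v=|\Phi|^2+\tfrac1{100}-t,\qquad u=7n/v,\qquad l(t)=(7n+2)(1+100t).\]
Then $\Box v\ge-7$, so $\Box u\le u^2/n$. On the parabolic boundary, $u\le7n$ where $|\Phi|\ge1$, and $u\le700n$ elsewhere. So $R+l-u>0$ there. At a first zero of this function we would have
\[0\ge\Box(R+l-u)\ge\frac2n(u-l)^2+\dot l-\frac{u^2}n\ge\dot l-\frac2nl^2>0,\]
because $\frac2nl^2\le60(7n+2)$. Hence $R>u-l$ for all $t<1/100$. As $R$ is bounded, $\Phi(\cdot,t)$ cannot vanish when $t$ is close to $1/100$.
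\end{proof}

\begin{prop}\label{prop:persist}
For each sufficiently large $L$ and each flat torus $\mathbb T$ of dimension $n-4$ the following holds, with $r_L$ independent of $\mathbb T$. If a complete $4$-manifold $N$ contains $(\{r<r_L\},g_L)$ as an open subset, then $N\times\mathbb T$ is not the initial value of a complete solution on $[0,T_L+1]$.
\end{prop}

\begin{proof}
Write $T=T_L$. If the statement fails, there are complete solutions $g_k(t)$, $t\in[0,T+1]$, starting from products $N_k\times\mathbb T_k$ with $N_k\supset\{r<k\}$. In Steps 1 and 2 we lift them to $N_k\times\R^{n-4}$. The arguments apply to arbitrary translates in $\R^{n-4}$, so the conclusions are uniform in that factor. Let $g(t)$ be the product of $g_L(t)$ with the flat metric.

\smallskip
\noindent Step 1: Show that $g_k(t)\to g(t)$ locally smoothly for $t<T$.

Fix $T'<T$, and suppose the convergence holds up to a time $t_0<T'$, as it does for $t_0=0$. The metrics $g(t)$, $t\le T'$, have uniformly bounded geometry. So on each compact set, Lemma \ref{lem:pseudo} applies to $g_k$ at time $t_0$ for large $k$, with $\varrho$ independent of $t_0$ and of the set. Shi's local estimates with initial derivative bounds \cite[Chapter 3]{MT} give subsequential smooth limits up to the time $\min\{t_0+c\varrho^2,T'\}$. Each limit is complete with bounded curvature, so it equals $g(t)$ by \cite{CZ}. Finitely many such steps reach $T'$.

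\smallskip
\noindent Step 2: Control a distant collar up to time $T+1$.

Recall that $g_L$ approaches the hyperbolic space of curvature $-e^{-L}/3$. So we can fix $r_0$ such that, for large $k$, Lemma \ref{lem:pseudo} applies at time $0$ with $\varrho=L$ at all points of the collar $\{r_0/2\le r\le r_0\}$. By Theorem \ref{thm:sing}, $cL^2\ge T+1$. Hence near the collar, for all $t\le T+1$, the metrics $g_k(t)$ have $R\ge-1$. They are also uniformly equivalent to $g(0)$ there, and uniformly bounded in every $C^m$.

\smallskip
\noindent Step 3: Apply Lemma \ref{lem:neck}.

Let $U=\{r\le r_0\}\times\mathbb T_k$. For $t_*<T$ put $\varrho^2=800n(T-t_*)$. By Proposition \ref{prop:cyl}, there are $t_*$ arbitrarily close to $T$ such that $g(t_*)$ satisfies
\[R\ge750n\varrho^{-2},\qquad a\ge0.9\,s\qquad\text{on }\{s\le2\varrho\}.\]
For small $\varrho$ this set lies in $\{r<r_0/2\}$, as the curvature of the collar is bounded. Choose $\zeta$ with $\zeta(x)=x$ near $0$, $0\le\zeta'\le1$, and $\zeta=1$ on $[2,\infty)$. Define the smooth map
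\[\Phi_0=\varrho\,\zeta(s/\varrho)(\cos\theta,\sin\theta).\]
Since $a$ is nondecreasing, $|\nabla\Phi_0|^2=\zeta'^2+\varrho^2\zeta^2/a^2<\frac52$ with respect to $g(t_*)$. By Step 1, for large $k$ the metric $g_k(t_*)$ has $|\nabla\Phi_0|^2\le3$ and $R\ge-1$ on $U$, and $R\ge700n\varrho^{-2}$ on $\{|\Phi_0|<\varrho\}$.

Solve $\Box\Phi=0$ for $g_k(t)$ on $U\times[t_*,t_*+\varrho^2/100]$, with $\Phi=\Phi_0$ on the parabolic boundary. Then $|\Phi|\le\varrho$, and $\nabla\Phi$ is continuous by the $W^{2,1}_p$ theory. On the collar, $\Phi_0/\varrho$ does not depend on $t_*$ or $k$. So Step 2 and the boundary $W^{2,1}_p$ estimate give $|\nabla\Phi|\le C'\varrho$ on $\partial U$, with $C'\ge1$ independent of $t_*$ and $k$.

Fix $t_*$ with $C'\varrho\le1$, and then take $k$ large. Since $\Box|\nabla\Phi|^2=-2|\nabla^2\Phi|^2$, we have $|\nabla\Phi|^2\le3$ everywhere. By Lemma \ref{lem:neck}, $\Phi(\cdot,t)$ has no zero for some $t$. But $U$ is the product of a disk with $S^2\times\mathbb T_k$, and $\Phi(\cdot,t)$ has winding number one on the boundary of each disk. This is a contradiction.
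\end{proof}

\subsection{Construction of the examples}
We first make the end of $g_L$ cylindrical. We may assume $r_L\ge e^L$.

\begin{lem}\label{lem:cap}
For large $L$ and every $\sigma\ge\sigma(L)$, there is a metric \eqref{eq:ansatz} which equals $g_L$ on $\{r\le r_L\}$, satisfies $|\nabla^mRm|\le Ce^{-L}$, $m\le2$, elsewhere, and equals $ds^2+\sigma^2(d\theta^2+g_{S^2})$ outside a compact set.
\end{lem}

\begin{proof}
Multiply $A$ and $B$ by $1-\phi(\sqrt\eps(s-s_1))$, with $s_1$ large, and recover $a,b$ by integration. For $s\ge s_1$, the new $A,B$ are $O(\sqrt\eps)$, their first three derivatives are $O(\eps)$, and $b^{-2}\le\eps$. This gives the curvature bounds, and $a,b$ are eventually constant. Further out, increase $\log a$ and $\log b$ to $\log\sigma$ sufficiently slowly.
\end{proof}

Writing $r=b$ everywhere, these metrics satisfy, for some $C_0=C_0(n)$,
\begin{equation}\label{eq:cap}
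|Rm|\le C_0(r^{-3}+e^{-L}),\qquad|\nabla^mRic|\le C_0e^{-L},\quad m=0,1,2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:life}]
Only the upper bound remains. By monotonicity of $T_n$ we may assume that $L=\log(1/\eps)$ is large. Double the metric of Lemma \ref{lem:cap} along its cylindrical end, and take the product with a flat torus. By Proposition \ref{prop:persist} and Theorem \ref{thm:sing}, the flow from this metric on $S^2\times S^2\times\mathbb T$ becomes singular by the time $CL$. Multiplying the metric by $2C_0$ gives $|Rm|\le1$ and $|Ric|\le\eps$.
\end{proof}

For the noncompact examples, take sequences $L_j\to\infty$ and $\nu_j\to0$ with
\begin{equation}\label{eq:scales}
\nu_j^2L_j\to0,\qquad\nu_jL_j\ge1.
\end{equation}
We discard finitely many terms whenever necessary. Multiply the metric of Lemma \ref{lem:cap}, for $L=L_j$, by $\nu_j^2$. Cut it off after a cylindrical piece of length $D_j$ and radius $\sigma_j$, and call the result the $j$-th \emph{cap}. Its subset $\{r\le1/\nu_j\}$ is the $j$-th \emph{core}.

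Fix a metric on a pair of pants $\Pi$ which is a product near the boundary circles, each of length $2\pi$. The $j$-th \emph{block} is $\Pi\times S^2$, with the product metric multiplied by $\sigma_j^2$. Attach the $j$-th cap to its first boundary component. Join its second boundary component to the third one of the next block by a long tube $ds^2+\sigma(s)^2(d\theta^2+g_{S^2})$. Close the free boundary of the first block with a similarly scaled product of a disk and $S^2$. Let $M$ be the product of the resulting complete $4$-manifold with a flat torus of dimension $n-4$.

This manifold is not the initial value of any complete solution. Indeed, rescaling a solution on $[0,T]$ by $\nu_j^{-2}$ gives one on $[0,T/\nu_j^2]$. By \eqref{eq:scales} and Theorem \ref{thm:sing}, $T/\nu_j^2>T_{L_j}+1$ for large $j$, which contradicts Proposition \ref{prop:persist}.

By \eqref{eq:cap} and \eqref{eq:scales}, the $j$-th cap satisfies $|Rm|\le2C_0\nu_j^{-2}$, and outside its core $|Rm|\le C_0(\nu_j+\nu_j^{-2}e^{-1/\nu_j})$. It is Ricci-flat on $\{r\le L_j\}$, which contains all points within distance $\nu_jL_j-1$ of the core. Choose $\sigma_j$ large and the tubes long. Then $|Rm|$ outside the cores, and $|\nabla^mRic|$, $m\le2$, everywhere, are smaller than any prescribed positive number, and they tend to zero at infinity. The lengths $D_j$ remain free.

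\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose $F\le C_F(1+d^2+\ell)$, and let $\tau=\min\{1/C_F,1/e\}$. Members of $\mathcal M_F$ satisfy $|Ric|(y)\le\exp(1+d(x,y)^2-\tau|Rm|(x))$, which implies \eqref{eq:H}. So (a) implies (b) by Theorem \ref{thm:exist}. Clearly (b) implies (c).

If (a) fails, there are $d_j,\ell_j$ such that $K_j=F(d_j,\ell_j)$ satisfies $K_j/(1+d_j^2+\ell_j)\to\infty$. Put
\[\nu_j^2=2C_0/K_j,\qquad L_j=\ell_j+(d_j+1)/\nu_j.\]
Then \eqref{eq:scales} holds. Construct $M$ with $|Ric|\le1$, with $|Rm|\le F(0,0)$ outside the cores, and with $F(D_j,0)\ge K_j$. It suffices to show that $M\in\mathcal M_F$.

We need only consider $x$ in a core, say the $j$-th, so that $|Rm|(x)\le K_j$. Let $Ric(y)\ne0$. If $y$ is outside the $j$-th cap, then $d(x,y)\ge D_j$, and the required inequality holds. If $y$ is in the $j$-th cap, then
\[d(x,y)\ge\nu_jL_j-1\ge d_j,\qquad|Ric|(y)\le C_0\nu_j^{-2}e^{-1/\nu_j}e^{-\ell_j}\le e^{-\ell_j}.\]
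Again $K_j\le F(d(x,y),-\log|Ric|(y))$. Hence (c) fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:non}]
Take $L_j=j$ and $\nu_j=j^{-3/4}$ for large $j$, and let $p$ lie in the first block. Arrange that $|\nabla^mRic|\le1$ for $m\le2$, that $|Rm|\le\min\{1,\omega(0)\}$ outside the cores, and that $\omega(D_j)\ge2C_0\nu_j^{-2}$. Then $|Rm|\le\omega(d(p,\cdot))$. Since $\nu_jL_j\to\infty$, the support of $Ric$ is at distance more than $1$ from the cores. So $\rho_x\ge1$ on this support, and the definition of $\rho_x$ gives (i) there, for any $\alpha$ and $\beta=\alpha+C$. Off the support, (i) is trivial.
\end{proof}

\end{document}
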